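\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\def \C{{\mathbb C}}
\def \R{{\mathbb R}}
\def \Z{{\mathbb Z}}
\def \Q{{\mathbb Q}}
\def \T{{\mathbb T}}
\def \im{{\rm Im}\,}

\begin{document}

\title{Resonances and invariant tori of algebraic Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a real polynomial, or more generally algebraic, Hamiltonian with an elliptic equilibrium. We show that invariant Lagrangian tori have density one at the equilibrium if the ratios of the frequencies are algebraically independent and, in two degrees of freedom, as soon as the ratio is irrational. Neither a Diophantine nor a twist condition is assumed. For algebraically independent ratios we also prove that an algebraic Birkhoff normal form forces integrability.
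\end{abstract}

\section{Introduction}

Let $H$ be a real analytic function near the origin of $\R^{2d}$, $d\geq 2$, of the form
\begin{equation}\label{ham}
H=\omega\cdot I+O_3,\qquad I_j=(p_j^2+q_j^2)/2,
\end{equation}
where $\omega$ is non-resonant, that is, $k\cdot\omega\neq 0$ for all non-zero $k\in\Z^d$. By an invariant torus we mean a real analytic Lagrangian torus which is preserved by the flow of $H$ and on which this flow is conjugate to a linear one. We call the equilibrium {\it KAM stable} if the invariant tori contained in any given neighbourhood of the origin have Lebesgue density one at the origin. We do not ask the tori to have Diophantine frequencies, since for a Liouville vector $\omega$ this would exclude even $H=\omega\cdot I$.

A formal symplectic change of variables turns $H$ into a power series $N(I)$, its Birkhoff normal form. The normal form is {\it degenerate} if $\gamma\cdot\nabla N=0$ for some non-zero real vector $\gamma$. Eliasson, Fayad and Krikorian \cite{EFK} have shown that a non-degenerate normal form guarantees KAM stability, whatever the arithmetic nature of $\omega$. Herman \cite{H} conjectured that in the Diophantine case the tori have positive measure even when $N$ is degenerate. For $d=2$ this follows from a theorem of R\"ussmann \cite{R1}. In higher dimension, Garay and van Straten \cite{GS1} have proposed a proof under Bruno's arithmetic condition, and the recent preprint \cite{Inv} constructs the tori near Diophantine fixed points of symplectic maps. Analyticity matters here: for $d\geq 3$ there are smooth counterexamples with arbitrary frequencies \cite{FS}.

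This leaves the case of a degenerate normal form with Liouville frequencies. For analytic Hamiltonians the conjecture is expected to fail there, and Fayad and Krikorian \cite[\S 4.2]{FK} ask for an example. We know of no result in the positive direction, even for polynomials in two degrees of freedom.

Our aim is to show that the tori do exist when $H$ is {\it algebraic}, that is, when $\Pi(p,q,H(p,q))=0$ for some non-zero real polynomial $\Pi$. We prove (Theorem \ref{main} and Corollary \ref{two}) that the equilibrium of an algebraic Hamiltonian is KAM stable in each of the following cases:
\begin{itemize}
\item $d=2$, and $\omega$ is any non-resonant vector;
\item $d$ is arbitrary, and $\omega_2/\omega_1,\dots,\omega_d/\omega_1$ are algebraically independent over $\Q$.
\end{itemize}
The first statement settles the problem for algebraic Hamiltonians with two degrees of freedom. The second one omits only countably many algebraic hypersurfaces, so it applies to a set of frequencies which is residual and of full measure, whereas the Bruno vectors form a meagre set. For the same frequencies, $H$ is integrable whenever $N$ is algebraic (Theorem \ref{integr}); this is a case of the question whether convergence of the normal form implies integrability \cite[\S 4.5]{FK}. There is also a statement with no algebraicity assumption: in an analytic family parametrized by the frequencies, all non-resonant members outside a proper analytic subset are KAM stable (Corollary \ref{families}).

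Transcendental frequencies can be moved without destroying algebraic identities, so an algebraic Hamiltonian with a degenerate normal form belongs to a whole family of such. In the first part we show that, in a real family, degeneracy cancels the poles of the normalizing transformation along all resonances which involve a degenerate direction. In the second part the maximum principle carries the convergence of the Lindstedt series from complex Diophantine frequencies across these resonances. The third part treats algebraic Hamiltonians.

Several ingredients come from earlier work. Adjusting the frequencies by a counterterm goes back to Moser \cite{M} and is the method of \cite{EFK}. Normal forms with coefficients meromorphic in the frequencies are studied in \cite{GS1}, \cite{GS2}. That the vanishing of Poincar\'e's obstructions should force convergence is the theme of de la Llave's paper \cite{L} (see also \cite{LS}), and P\'erez-Marco \cite{PM} has used complex parameters to propagate the convergence of normal forms. In one degree of freedom, the positivity used in Proposition \ref{removable} is a known reason why a Hamiltonian centre with a homogeneous nonlinearity cannot be isochronous (cf. \cite{CD}).

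For $d\geq 3$ our answer is not complete: Liouville vectors with algebraically dependent ratios are not covered. Remark \ref{limits} explains the obstacle.

\section{Removable resonances}

We use the coordinates
$$z_j=(p_j+iq_j)/\sqrt2=\sqrt{I_j}\,e^{i\theta_j},\qquad w_j=(p_j-iq_j)/\sqrt2=\sqrt{I_j}\,e^{-i\theta_j}$$
and the bracket $\{F,G\}=\partial_IF\cdot\partial_\theta G-\partial_\theta F\cdot\partial_IG$. The symbol $O_m$ denotes a series of order at least $m$ in $(z,w)$, and degrees are counted in these variables. The monomial $z^aw^b$ has {\it weight} $a-b$, and $F_k$ is the part of $F$ of weight $k\in\Z^d$; series of weight zero are series in $I$. If $F$ is real, then $F_k$ and $F_{-k}$ are complex conjugate at real points. For any vector $\gamma$ put $\partial_\gamma=\gamma\cdot\partial_I$. Then
\begin{equation}\label{brackets}
\{Z(I),F_k\}=i(\partial_kZ)F_k,\qquad \{F_k,G_{-k}\}=-i\,\partial_k(F_kG_{-k}).
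\end{equation}
We write $|k|=\sum|k_j|$ for the vectors named $k$, and use the maximum norm for all others.

Let $D\subset\C^d$ be a polydisc centred at a real non-resonant vector $\omega$; we allow ourselves to shrink it. A {\it family} is a function
$$H(\xi;z,w)=\xi\cdot I+O_3,$$
holomorphic near $\bar D\times\{0\}$ and real for real $\xi,p,q$.

Recall how one normalizes it. At step $m\geq 3$, all terms of degree less than $m$ already have weight zero. Let $R$ be the sum of the terms of degree $m$ and non-zero weight. Composition with the time-one map of the real Hamiltonian
$$\chi_m=\sum_{k\neq 0}\frac{R_k}{i\,k\cdot\xi}$$
removes $R$. The product of these maps is a formal symplectic transformation $\Psi$ with $H\circ\Psi=N(\xi;I)$. The coefficients of $\chi_m$ are holomorphic functions on $D$ divided by products of forms $k\cdot\xi$ with $0<|k|\leq m$. Any other normalization tangent to the identity gives the same series $N$ (see \cite{SM}).

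\begin{lemm}\label{second} Let $Z$ be the part of weight zero of the Hamiltonian at step $m$. Then
\begin{equation}\label{formula}
N=Z-\frac12\sum_{k\neq 0}\frac{\partial_k(R_kR_{-k})}{k\cdot\xi}+O_{2m-1}.
\end{equation}
\end{lemm}

{\it Proof:} Write the Hamiltonian as $Z+Y$, so that $Y=R+O_{m+1}$. The series $\chi=\sum_{k\neq 0}Y_k/(i\partial_kZ)$ equals $\chi_m+O_{m+1}$ and satisfies $\{\chi,Z\}=-Y$. Its time-one map transforms $Z+Y$ into
$$Z+\tfrac12\{\chi,Y\}+O_{3m-4}=Z+\tfrac12\{\chi_m,R\}+O_{2m-1}.$$
The remaining terms of non-zero weight have degree at least $2m-2$, and removing them does not change the part of weight zero in degrees up to $2m-2$. The part of weight zero of $\{\chi_m,R\}$ is given by (\ref{brackets}).

\medskip

Let $S\subset\{1,\dots,d\}$. A vector $k$ {\it meets} $S$ if $k_j\neq 0$ for some $j\in S$, and {\it avoids} $S$ otherwise. We say that {\it the resonances meeting $S$ are removable} if there is one polydisc $D$ on which, for every $m$, the coefficients of $\chi_m$ can be written with denominators involving only those forms $k\cdot\xi$, $0<|k|\leq m$, for which $k$ avoids $S$.

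\begin{prop}\label{removable} (1) Suppose that $\partial_{\gamma(\xi)}N(\xi;I)=0$ for a holomorphic map $\gamma:D\to\C^d$ with $\gamma_j(\omega)\neq 0$ for all $j\in S$. Then the resonances meeting $S$ are removable.

(2) If all coefficients of $N$ are holomorphic on $D$, the same holds for $S=\{1,\dots,d\}$.
\end{prop}

{\it Proof:} Shrink $D$ so that the forms $k\cdot\xi$ with $0\neq k\in\{0,\pm1\}^d$ have no zeros on it, and in case (1) also the functions $\gamma_j$, $j\in S$. We argue by induction on $m$. At step $m$ the coefficients of $Z$ and $R$ have only the permitted denominators. It suffices to show that, for each primitive $k$ meeting $S$, all the $R_{nk}$, $n\neq 0$, are divisible by $k\cdot\xi$.

Let $L$ be the intersection of $D$ with the hyperplane $k\cdot\xi=0$. If $L$ is empty, there is nothing to prove. Otherwise $|k_i|\geq 2$ for some $i$, and $L$ has real points, since it contains the real part of each of its points. Put
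$$P=\sum_{n\geq 1}R_{nk}R_{-nk}.$$
This is a polynomial in $I$, divisible by $\prod_jI_j^{|k_j|}$. The weights $\pm nk$ contribute $-\partial_kP/(k\cdot\xi)$ to (\ref{formula}), and no other term of degree $2m-2$ has a pole along $L$. Fix a real point $\xi\in L$ at which none of the finitely many other denominators vanishes. At this point we obtain $\partial_k\partial_\gamma P=0$ in case (1), and $\partial_kP=0$ in case (2).

A polynomial which is divisible by $I_j$ and killed by $\partial_e$, where $e_j\neq 0$, is zero, because it is constant on lines which all meet the hyperplane $I_j=0$. In case (2) this gives $P=0$ at once. In case (1), $\partial_\gamma P$ is divisible by $I_i$ and killed by $\partial_k$, so $\partial_\gamma P=0$. Now choose $j\in S$ with $k_j\neq 0$. Since $P$ is divisible by $I_j$ and $\gamma_j(\xi)\neq 0$, again $P=0$.

For real $p,q$ one has $P=\sum_{n\geq 1}|R_{nk}|^2$. Hence all the $R_{nk}$ vanish at $\xi$. Such points $\xi$ fill a non-empty open subset of $L\cap\R^d$, and $L$ is convex. So the numerators of the coefficients of $R_{nk}$ vanish on $L$, and are therefore divisible by $k\cdot\xi$.

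\begin{rema}\label{complex} Reality is essential. The complex Hamiltonian $\xi\cdot I+z_1^2w_2$ has the normal form $\xi\cdot I$, but $\chi_3$ has a pole along $2\xi_1=\xi_2$.
\end{rema}

\section{Invariant tori}

Until Theorem \ref{criterion}, we fix a family $H$ and a set $S$ such that

\smallskip

(A) the resonances meeting $S$ are removable;

(B) $\partial_kN(\omega;I)\neq 0$ for every non-zero $k\in\R^d$ avoiding $S$.

\smallskip

\noindent We shall prove that $H(\omega;\cdot)$ is KAM stable.

By (B) and compactness, there are an integer $\mu\geq 1$ and a number $b>0$ with the following property: for each real $k$ avoiding $S$ one can find an integer $0\leq m\leq\mu$ and a real unit vector $e$ such that
\begin{equation}\label{twist}
|\partial_e^m\partial_kN(\omega;0)|\geq b|k|.
\end{equation}
Put $\tau=\mu(d+1)$ and $M=50\mu^2+2$. Shrink $D$ so that $k\cdot\xi\neq 0$ on $\bar D$ for $0<|k|<M$. The steps $m<M$ of the normalization are then analytic changes of variables, which affect neither the assumptions nor the conclusion. So we may suppose that
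$$H=Z(\xi;I)+O_M,\qquad \chi_m=0\ \mbox{ for }m<M,$$
where $Z$ is the part of $N$ of degree less than $M$. Let $10a$ be the radius of $D$, with $a\leq 1/2$.

Fix $\delta\in(0,1)$, put $B=[\delta,1]^d$, and let ${\cal C}$ be the complex $\delta/2$-neighbourhood of $B$. Constants may depend on $H$ and $\delta$. A ball of radius about $s$ is studied by means of the rescaled Hamiltonian
$$H_s(\xi;\theta,I)=s^{-2}H(\xi;sz,sw)=\xi\cdot I+O(s).$$

\subsection{The Lindstedt series}

Given $\varpi\in D$ and $c\in{\cal C}$, we look for a parameter $\xi=\varpi+\lambda$ and a torus
$$\theta=\phi+u(\phi),\qquad I=c+v(\phi)$$
on which $H_s$ induces the flow $\dot\phi=\varpi$. Here $u,v$ are holomorphic and $2\pi$-periodic in a strip around $\R^d$. With ${\cal L}=\varpi\cdot\partial_\phi$, the equations are
\begin{equation}\label{inv}
\begin{aligned}
\varpi+{\cal L}u&=\partial_IH_s(\varpi+\lambda;\phi+u,c+v),\\
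{\cal L}v&=-\partial_\theta H_s(\varpi+\lambda;\phi+u,c+v).
\end{aligned}
\end{equation}
Denoting the mean value in $\phi$ by $\langle\cdot\rangle$, we also require that
\begin{equation}\label{norm}
\langle u\rangle=0,\qquad v\cdot d(\phi+u)\ \mbox{ is an exact form in }\phi.
\end{equation}
The second condition makes the torus Lagrangian. For $Z$ in place of $H$, there is the solution $f^0=(\lambda^0,0,0)$, where $\lambda^0$ is defined by
$$\nabla Z(\varpi+\lambda^0;s^2c)=\varpi.$$
It is holomorphic and of size $O(s^2)$ for $|\varpi-\omega|\leq 8a$, $c\in{\cal C}$ and small $s$. Let $f^0_n$ be its Taylor coefficients in $s$.

\begin{lemm}\label{lind} There is a formal solution $f=(\lambda,u,v)=\sum_{n\geq 1}s^nf_n$ of (\ref{inv}), (\ref{norm}) with the following properties.

(1) The coefficient $f_n$ is a trigonometric polynomial in $\phi$, real for real arguments. It is holomorphic in $(\varpi,c)\in D\times{\cal C}$ outside the hyperplanes $k\cdot\varpi=0$, where $k$ avoids $S$ and $0<|k|\leq n+2$.

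(2) One has $f_n=f_n^0$ for $n<M-2$.

(3) For a non-resonant complex $\varpi$, it is the only formal solution without constant term.
\end{lemm}

{\it Proof:} After rescaling, $\Psi$ becomes the product $\Psi_s(\xi;\phi,c)$ of the time-one maps of $s^{m-2}\chi_m$. This is an exact symplectic map, formal in $s$, and
$$H_s\circ\Psi_s=s^{-2}N(\xi;s^2c).$$
For fixed $c$, the map $\phi\mapsto\Psi_s(\xi;\phi,c)$ thus parametrizes a formal invariant torus of frequency $\nabla N(\xi;s^2c)=\xi+O(s^2)$. Solve the equation $\nabla N(\varpi+\lambda;s^2c)=\varpi$ for the series $\lambda$, substitute $\xi=\varpi+\lambda$, and translate $\phi$ so that $\langle u\rangle=0$. This gives a solution. Its coefficient $f_n$ is obtained from $H$ and the $\chi_m$, $m\leq n+2$, by differentiation, ring operations and averaging. So (1) follows from (A), and (2) from the vanishing of $\chi_m$ for $m<M$.

For (3), the terms of order $n$ in (\ref{inv}) and (\ref{norm}) express ${\cal L}u_n-\lambda_n$, ${\cal L}v_n$ and $\langle v_n\rangle$ through terms of lower order, and give $\langle u_n\rangle=0$. Since ${\cal L}$ is injective on functions of mean zero, and its image consists of functions of mean zero, this determines $f_n$.

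\subsection{Convergence}

Let $\rho>0$ be small. Put $\kappa=\rho^{6\mu}$ and $\tau'=\tau+2d+3$. We denote by $\|f_n(\varpi)\|$ the supremum over $|\im\phi|<1/4$ and $c\in{\cal C}$.

\begin{lemm}\label{dioph} Fix $b_1\in(0,1]$. If $\rho$ is small enough, then $\|f_n(\varpi)\|\leq\rho^{-n}$ for all $n$ and all $\varpi\in\C^d$ such that $|\varpi-\omega|\leq 4a$ and
\begin{equation}\label{dc}
|k\cdot\varpi|\geq b_1\kappa|k|^{-\tau'}\quad\mbox{for all non-zero }k\in\Z^d.
\end{equation}
\end{lemm}

{\it Proof:} Put $r=\rho^{12\mu+1}$. For $|s|<\rho$ and $c\in{\cal C}$, set $I=c+y$ and replace $\xi$ by the parameter $\eta=\nabla Z(\xi;s^2c)-\varpi$. On the domain $|\eta|<r^{1/2}$, $|\im\theta|<1$, $|y|<r$ we get
$$H_s=E(\eta)+(\varpi+\eta)\cdot y+P,\qquad |P|\leq C(r^2+\rho^{M-2})\leq r^{7/4}.$$
Here $P$ consists of the terms of order at least two in $y$ coming from $Z$, and of the rescaled remainder $O_M$; it vanishes for $s=0$. Moreover $r^{1/2}/\kappa\to 0$ as $\rho\to 0$.

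So Theorem \ref{kam} of the Appendix applies, with the constant $b_1\kappa$, the exponent $\tau'$ and the additional parameters $s,c$. After a translation of $\phi$ by at most $r^{1/4}$, it yields a solution of (\ref{inv}), (\ref{norm}). This solution is holomorphic and bounded by $1$ for $|s|<\rho$, $c\in{\cal C}$, $|\im\phi|<1/4$, and vanishes for $s=0$. Its Taylor coefficients are the $f_n(\varpi)$ by Lemma \ref{lind}(3), and Cauchy's inequality concludes the proof.

\medskip

We can now drop the Diophantine inequalities for all $k$ which meet $S$. Let $\Delta$ be the set of real $\varpi$ with $|\varpi-\omega|\leq a$ such that
$$|k\cdot\varpi|\geq\kappa|k|^{-\tau}\quad\mbox{for all non-zero }k\in\Z^d\mbox{ avoiding }S,$$
and put $h_n=\kappa(n+2)^{-\tau-1}/6$.

\begin{prop}\label{max} If $\rho$ is small enough, then $f_n$ is holomorphic and satisfies $\|f_n(\varpi)\|\leq\rho^{-n}$ on the complex $h_n$-neighbourhood of $\Delta$. If $S=\{1,\dots,d\}$, this holds on the whole polydisc $|\varpi-\omega|\leq 2a$.
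\end{prop}

{\it Proof:} Let $\varpi$ be such a point. We construct a disc centred at $\varpi$ which contains no pole of $f_n$ and whose boundary satisfies (\ref{dc}). Choose $\epsilon>0$ with $2\epsilon\sum_{k\neq 0}|k|^{-d-1}<1$.

First we choose a direction $\nu$ in the box defined by $0\leq\nu_j\leq 1$ for $j\in S$ and $0\leq\nu_j\leq h_n$ for $j\notin S$, such that
$$|k\cdot\nu|\geq\begin{cases}\epsilon|k|^{-d-1}&\mbox{if $k$ meets $S$},\\ \epsilon h_n|k|^{-d-1}&\mbox{if $k\neq 0$ avoids $S$}.\end{cases}$$
This is possible because each $k$ excludes a proportion at most $2\epsilon|k|^{-d-1}$ of the box. Let $\zeta_k$ be the root of $k\cdot(\varpi+\zeta\nu)=0$. For the same reason, there is a radius $t\in[a,2a]$ with $\bigl|t-|\zeta_k|\bigr|\geq\epsilon a|k|^{-d-1}$ for all $k\neq 0$. On the circle $|\zeta|=t$ we then have
$$|k\cdot(\varpi+\zeta\nu)|\geq\epsilon a|k|^{-d-1}|k\cdot\nu|.$$
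If $k$ meets $S$, the right side is at least $\epsilon^2a|k|^{-2d-2}$. If $k$ avoids $S$ and $|k|>n+2$, it is at least $\epsilon^2a\kappa|k|^{-\tau'}/6$.

Finally, if $k$ avoids $S$ and $0<|k|\leq n+2$, then on the whole disc $|\zeta|\leq t$
$$|k\cdot(\varpi+\zeta\nu)|\geq\kappa|k|^{-\tau}-2h_n|k|\geq\tfrac12\kappa|k|^{-\tau}.$$
By Lemma \ref{lind}(1), the disc contains no pole of $f_n$. It lies within distance $4a$ of $\omega$, and its boundary satisfies (\ref{dc}) with $b_1=\min(1/2,\epsilon^2a/6)$, a constant independent of $n$ and $\rho$. Now apply Lemma \ref{dioph} and the maximum principle. If $S=\{1,\dots,d\}$, no $k\neq 0$ avoids $S$, so the proximity of $\varpi$ to $\Delta$ is not used.

\subsection{Density of the tori}

From now on take $s=\rho^2$, so that $\kappa=s^{3\mu}$. For $\varpi\in\Delta$ and $c\in B$, the Lindstedt series converges on a disc of radius $\rho$ by Proposition \ref{max}, and its sum is small on the disc of radius $2s$. It therefore defines a real invariant torus of $H_s(\varpi+\lambda;\cdot)$. We have to show that $\varpi+\lambda=\omega$ can be achieved for most $c$.

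Choose smooth functions $\psi_n$ on $\R^d$ which equal $1$ on $\Delta$, are supported in its $h_n/2$-neighbourhood, and satisfy $|\partial^\alpha\psi_n|\leq C_\alpha h_n^{-|\alpha|}$. Put
$$(\tilde\lambda,\tilde u,\tilde v)=\sum_{n\geq M-2}s^n\psi_n(\varpi)(f_n-f_n^0).$$
By Lemma \ref{lind}(2), $f=(\lambda^0+\tilde\lambda,\tilde u,\tilde v)$ for $\varpi\in\Delta$. By Proposition \ref{max} and Cauchy's inequalities, the $C^\mu$-norm of $(\tilde\lambda,\tilde u,\tilde v)$ in the real variables $(\varpi,c,\phi)$ is at most
\begin{equation}\label{tail}
C\sum_{n\geq M-2}\rho^nh_n^{-\mu}\leq C'\rho^{M-2}\kappa^{-\mu}=C's^{22\mu^2}.
\end{equation}

The equation $\varpi+\lambda^0+\tilde\lambda=\omega$ is equivalent to
$$\varpi=\nabla Z\bigl(\omega-\tilde\lambda(\varpi,c);s^2c\bigr).$$
The right side is a contraction of the real ball $|\varpi-\omega|\leq a$. Its fixed point $\varpi(c)$ is smooth, with $C^\mu$-norm bounded independently of $s$, by the implicit function theorem. Substituting it back and using (\ref{tail}), we get
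\begin{equation}\label{freq}
\varpi(c)=\nabla Z(\omega;s^2c)+O(s^{2\mu+1})\quad\mbox{in }C^\mu(B).
\end{equation}

\begin{lemm}\label{measure} The set of $c\in B$ with $\varpi(c)\notin\Delta$ has measure $O(s)$.
\end{lemm}

{\it Proof:} Let $k\neq 0$ avoid $S$, and take $m,e$ as in (\ref{twist}). The series $Z$ and $N$ agree up to degree $\mu+1$ in $I$. So, for small $s$, (\ref{freq}) gives
$$|(e\cdot\partial_c)^m(k\cdot\varpi(c))|\geq\tfrac12b|k|s^{2m}\geq\tfrac12bs^{2\mu}\quad\mbox{on }B.$$
If $m=0$, the inequality $|k\cdot\varpi(c)|<\kappa|k|^{-\tau}$ has no solutions. If $m\geq 1$, we use the following standard fact (see \cite{R2}): a real function $g$ on an interval with $|g^{(m)}|\geq\beta$ satisfies $|g|\leq t$ only on a set of length at most $C_m(t/\beta)^{1/m}$. Applied on the lines parallel to $e$, it shows that the solutions have measure at most
$$C(s^{\mu}|k|^{-\tau})^{1/m}\leq Cs|k|^{-d-1}.$$
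Summing over $k$ gives the lemma.

\medskip

We can now state the result of this section. Call a Hamiltonian (\ref{ham}) {\it integrable} if it has $d$ analytic first integrals $J_j=I_j+O_3$ in involution. By Vey's theorem \cite{V}, it is then a function of the actions in suitable analytic symplectic coordinates.

\begin{theo}\label{criterion} Under the assumptions (A) and (B), the equilibrium of $H(\omega;\cdot)$ is KAM stable. If $S=\{1,\dots,d\}$, then $H(\omega;\cdot)$ is integrable.
\end{theo}

{\it Proof:} Consider the map
$$\Theta_s(\phi,c)=\bigl(\phi+\tilde u(\varpi(c),c,\phi),\ c+\tilde v(\varpi(c),c,\phi)\bigr)$$
on $\T^d\times B$. By (\ref{tail}) it tends to the identity in $C^1$ as $s\to 0$, so it is an embedding with Jacobian $1+o(1)$. Whenever $\varpi(c)\in\Delta$, it sends $\T^d\times\{c\}$ to an invariant torus of $H_s(\omega;\cdot)$. By Lemma \ref{measure}, these tori fill a proportion at least $(1-\delta)^d-o(1)$ of the polydisc $\{I_j\leq 1\}$. Undoing the rescaling gives the same proportion of $\{I_j\leq s^2\}$, with tori of size $O(s)$. Since $\delta$ is arbitrary, this is KAM stability.

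Let $S=\{1,\dots,d\}$. Fix one small $\rho$ and let $s$ be a complex variable again. By Proposition \ref{max}, $f$ is holomorphic in $(s,\varpi,c,\phi)$ for $|s|<\rho$, $|\varpi-\omega|<2a$. Solve $\varpi+\lambda=\omega$ for small $s$ and substitute the result in $(\phi+u,c+v)$. We obtain a map holomorphic in $(s,\phi,c)$ and equal to the identity for $s=0$. By the construction in Lemma \ref{lind}, its Taylor series in $s$ is $\Psi_s(\omega;\phi,c)$, up to a translation of $\phi$ depending on $s$ and $c$.

The $c$-component of the inverse map thus has the Taylor series $\sum s^{n-2}J^{(n)}$, where the $J^{(n)}$ are the homogeneous parts of the formal first integrals $J=I\circ\Psi^{-1}$. Hence $|J^{(n)}|\leq C^n$ on some fixed ball of $\C^{2d}$. As $J^{(n)}$ is a polynomial of degree $n$, the same bound holds on the unit ball with a larger $C$. So $J$ converges.

\begin{coro}\label{families} Let $U\subset\R^d$ be open and connected, and let $H(\xi;p,q)=\xi\cdot I+O_3$ be real analytic near $U\times\{0\}$. There is a non-zero analytic function $g$ on $U$ such that $H(\omega;\cdot)$ is KAM stable for every non-resonant $\omega\in U$ with $g(\omega)\neq 0$.
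\end{coro}

{\it Proof:} The condition $\partial_\gamma N=0$ is a system of linear equations in $\gamma$ over the field of fractions of the ring of analytic functions on $U$. Let $S$ be the set of those $j$ for which some solution has $\gamma_j\neq 0$. Choose a solution $\gamma$ with analytic coordinates such that $\gamma_j\neq 0$ for all $j\in S$.

For $j\notin S$, the $j$-th coordinate vanishes on all solutions. So its product with some non-zero analytic function $g_j$ is a finite combination of the equations, with analytic coefficients. Put $g=\prod_{j\in S}\gamma_j\prod_{j\notin S}g_j$. If $\omega$ is non-resonant and $g(\omega)\neq 0$, then (A) holds by Proposition \ref{removable}. Every real solution at $\omega$ has zero coordinates outside $S$, which gives (B).

\section{Algebraic Hamiltonians}

To apply Theorem \ref{criterion} to a single Hamiltonian, we let its coefficients vary.

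\begin{lemm}\label{move} Let $K\subset\R$ be a finitely generated field containing algebraically independent numbers $\omega_1,\dots,\omega_d$. There is a homomorphism $\iota$ from $K$ to the ring of germs of real analytic functions of $\xi$ at $\omega$, such that $\iota(\omega_j)=\xi_j$ and $\iota(x)(\omega)=x$ for all $x\in K$.
\end{lemm}

{\it Proof:} Complete the $\omega_j$ to a transcendence basis of $K$, and let $K_0$ be the field generated by the added elements. Let $\iota$ be the identity on $K_0$ and send $\omega_j$ to $\xi_j$. A non-zero element of $K_0[\omega]$ goes to a polynomial which does not vanish at $\omega$, so $\iota$ extends to $K_0(\omega)$. A primitive element of $K$ over $K_0(\omega)$ is a simple root of its minimal polynomial $F$. By the implicit function theorem, it is the value at $\omega$ of an analytic root of $\iota(F)$, and we send it to this root.

\medskip

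Let $H$ be an algebraic Hamiltonian of the form (\ref{ham}), with $\omega_2/\omega_1,\dots,\omega_d/\omega_1$ algebraically independent over $\Q$. Multiplying $H$ by a real number transcendental over $\Q(\omega)$ only changes the time scale. So we may assume that $\omega_1,\dots,\omega_d$ are algebraically independent.

We use a version of Eisenstein's theorem due to Amerik, Bogomolov and Rovinsky \cite[Lemma 2.1]{ABR}: the coefficients of an algebraic power series in several variables, over a field of characteristic zero, lie in a finitely generated ring. Choose a finitely generated field $K\subset\R$ which contains the Taylor coefficients of $H$ in $(p,q)$ and the coefficients of a non-zero polynomial $\Pi$ with $\Pi(p,q,H)=0$. Apply $\iota$ to all these coefficients.

\begin{lemm}\label{spread} The series $\iota(H)$ is a family, and its value at $\xi=\omega$ is $H$. The normal form $N$ of $H$ has coefficients in $K$, and the normal form of $\iota(H)$ is $\iota(N)$.
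\end{lemm}

{\it Proof:} As a formal series in $(\xi-\omega,p,q)$, $\iota(H)$ is a root of the non-zero polynomial $\iota(\Pi)$, whose coefficients converge. By Artin's theorem \cite{A}, a formal solution of an analytic equation can be approximated to any order by convergent solutions. Since a non-zero polynomial has finitely many roots, $\iota(H)$ converges. In the variables $(p,q)$, each step of the normalization amounts to solving linear equations over $K$, and this commutes with $\iota$.

\begin{theo}\label{main} Let $H$ be an algebraic Hamiltonian of the form (\ref{ham}), such that $\omega_2/\omega_1,\dots,\omega_d/\omega_1$ are algebraically independent over $\Q$. Then the equilibrium is KAM stable.
\end{theo}

{\it Proof:} The space $\Gamma=\{\gamma\in\R^d\,|\,\partial_\gamma N=0\}$ is defined over $K$. Let $S$ be the set of those $j$ for which the $j$-th coordinate is not identically zero on $\Gamma$. No non-zero vector of $\Gamma$ avoids $S$, which is (B). Choose $\gamma\in\Gamma\cap K^d$ with $\gamma_j\neq 0$ for all $j\in S$. Applying $\iota$ to the identity $\partial_\gamma N=0$, we see that the family $\iota(H)$ and the map $\iota(\gamma)$ satisfy the assumption of Proposition \ref{removable}(1). This gives (A), and Theorem \ref{criterion} applies.

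\begin{theo}\label{integr} Under the assumptions of Theorem \ref{main}, $H$ is integrable in each of the following cases:

(1) $\partial_\gamma N=0$ for a real vector $\gamma$ with no zero coordinate;

(2) the coefficients of $N$ lie in a finitely generated ring, for instance, $N$ is a polynomial or an algebraic series.
\end{theo}

{\it Proof:} In case (1), the set $S$ of the previous proof is $\{1,\dots,d\}$. In case (2), enlarge $K$ so that it contains the generators of the ring. Their images under $\iota$ are holomorphic on a common polydisc, hence so are all coefficients of $\iota(N)$. Proposition \ref{removable}(2) then gives (A) for $S=\{1,\dots,d\}$, and (B) is empty. In both cases we conclude by Theorem \ref{criterion}. Algebraic series fall under (2) by the result of \cite{ABR} quoted above.

\begin{coro}\label{two} Every non-resonant elliptic equilibrium of an algebraic Hamiltonian with two degrees of freedom is KAM stable. If its normal form is degenerate, the Hamiltonian is integrable near the equilibrium.
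\end{coro}

{\it Proof:} If $N$ is non-degenerate, apply \cite{EFK}, or Theorem \ref{criterion} with $S=\emptyset$ to the family $H+(\xi-\omega)\cdot I$. Suppose that $\partial_\gamma N=0$ with $\gamma\neq 0$. Then $\gamma\cdot\omega=0$, so both coordinates of $\gamma$ are non-zero and $N$ is a series in $\omega\cdot I$.

If $\omega_2/\omega_1$ is transcendental, Theorems \ref{main} and \ref{integr} apply. If it is algebraic, then $\omega$ is Diophantine by Liouville's inequality. R\"ussmann's theorem (\cite{R1}; see also \cite{EFK}) states that an analytic Hamiltonian with Diophantine $\omega$, whose normal form is a series in $\omega\cdot I$, is brought to this form by a convergent symplectic transformation. So $H$ is integrable, and almost every point near the origin lies on an invariant torus.

\begin{rema}\label{limits} If $d\geq 3$ and the ratios are algebraically dependent, Lemma \ref{move} moves the frequencies only along a proper subvariety. Its intersection with a resonance hyperplane may have components without real points. There the vanishing of $P$ in Proposition \ref{removable} does not imply that of the $R_{nk}$, as Remark \ref{complex} shows. We do not know whether Theorem \ref{main} holds for all non-resonant $\omega$.
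\end{rema}

\section{Appendix: a KAM theorem for complex frequencies}

The counterterm theorem is usually stated for real frequencies. Since we need complex ones, we include a proof. It follows the scheme of P\"oschel's lecture \cite{P1}, with a linearly convergent iteration in the manner of R\"ussmann (see \cite{P2}). Put
$$W(r,t)=\{(\eta,\theta,y)\in\C^{3d}\ |\ |\eta|<r^{1/2},\ |\im\theta|<t,\ |y|<r\}.$$
All functions are $2\pi$-periodic in $\theta$, and $X_{\cal H}=(\partial_y{\cal H},-\partial_\theta{\cal H})$.

\begin{theo}\label{kam} For every $\tau>0$ there is a constant $c_0=c_0(d,\tau)>0$ with the following property. Let $0<\kappa\leq 1$, and let $\varpi\in\C^d$ satisfy $|k\cdot\varpi|\geq\kappa|k|^{-\tau}$ for all non-zero $k\in\Z^d$. Let $0<r^{1/2}\leq c_0\kappa$, and let
$${\cal H}=E(\eta)+(\varpi+\eta)\cdot y+P(\eta;\theta,y)$$
be holomorphic on $W(r,1)$, with $|P|\leq r^{7/4}$. Then there are $\eta_*$ and periodic holomorphic maps $u,v$ on $|\im\phi|<1/2$, with $|\eta_*|<r^{1/2}$, $|u|\leq r^{1/4}$, $|v|<r$, such that $\Theta=(\phi+u,v)$ satisfies
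$$(\varpi\cdot\partial_\phi)\Theta=X_{\cal H}(\eta_*;\Theta)$$
and the form $v\cdot d(\phi+u)$ is exact. If ${\cal H}$ depends holomorphically on additional parameters, then $\eta_*,u,v$ can be chosen holomorphic in them, and equal to zero at those parameters for which $P=0$.
\end{theo}

{\it Proof:} We first describe one step. Suppose that $|P|\leq r^{7/4}$ on $W(r,t)$. Take $0<\sigma<\min(1,t/3)$ and put $\Lambda=\kappa^{-1}\sigma^{-\tau-d-1}$. Assume that $\Lambda r^{1/2}\leq c_1$. Below, $C$ denotes constants depending only on $d$ and $\tau$. We first choose $\beta\leq 4^{-\tau-d-2}$ small in terms of these constants, and then $c_1$ small in terms of $\beta$.

Let $R=\sum_kR_k(\eta,y)e^{ik\cdot\theta}$ be the part of $P$ of degree at most one in $y$. By Cauchy's inequalities, $|R|\leq 2r^{7/4}$, and $|P-R|\leq 8\beta^2r^{7/4}$ for $|y|\leq 2\beta r$. The mean value of $R$ is $R_0=E_1(\eta)+b(\eta)\cdot y$, with $|b|\leq r^{3/4}$. Put
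$$F=\sum_{k\neq 0}\frac{R_ke^{ik\cdot\theta}}{i\,k\cdot\varpi},\qquad\mbox{so that}\quad\{F,\varpi\cdot y\}=R_0-R.$$
Then $|F|\leq C\sigma\Lambda r^{7/4}$ on $W(r,t-\sigma)$. For $|\im\theta|<t-2\sigma$ and $|y|<r/2$, we get
$$|\partial_yF|\leq C\sigma\Lambda r^{3/4}\leq\sigma,\qquad|\partial_\theta F|\leq C\Lambda r^{7/4}\leq\beta r.$$
Hence, for $0\leq x\leq 1$, the flow $T_x$ of $F$ maps the domain $|\im\theta|<t-3\sigma$, $|y|<\beta r$ into $|\im\theta|<t-2\sigma$, $|y|<2\beta r$. One has
$${\cal H}\circ T_1=E+E_1+(\varpi+\eta+b(\eta))\cdot y+P',$$
$$P'=\int_0^1\{F,(1-x)R_0+xR\}\circ T_x\,dx+\eta\cdot(y\circ T_1-y)+(P-R)\circ T_1.$$
The three terms of $P'$ are bounded by $C\Lambda r^{5/2}$, $C\Lambda r^{9/4}$ and $8\beta^2r^{7/4}$. Therefore
$$|P'|\leq C(c_1+\beta^2)r^{7/4}\leq(\beta r)^{7/4}.$$
On $|\eta|\leq r^{1/2}/2$ the derivative of $b$ is $O(r^{1/4})$. So for $|\eta_+|<(\beta r)^{1/2}$ the equation $\eta+b(\eta)=\eta_+$ has a unique solution in this ball, holomorphic in $\eta_+$. Combining it with $T_1$, we obtain a map from $W(\beta r,t-3\sigma)$ to a relatively compact part of $W(r,t)$, modulo periods. It transforms ${\cal H}$ into a Hamiltonian of the same form, with perturbation at most $(\beta r)^{7/4}$.

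Now iterate, with
$$r_n=\beta^nr,\qquad\sigma_n=2^{-n-4},\qquad t_0=1,\qquad t_{n+1}=t_n-3\sigma_n>5/8.$$
The quantity $\Lambda_nr_n^{1/2}$ is at least halved at each step, so all steps are possible if $c_0=16^{-\tau-d-1}c_1$. Compose the first $n$ maps and set the last parameter equal to zero. This gives a value $\eta_n$ and an exact symplectic map $\Phi_n$, defined for $|\im\theta|<t_n$, $|y|<r_n$, such that
$${\cal H}(\eta_n;\Phi_n)={\rm const}+\varpi\cdot y+P_n,\qquad|P_n|\leq r_n^{7/4}.$$
The map $\Phi_n$ displaces $\theta$ by at most $\sum_jC\Lambda_jr_j^{3/4}\leq r^{1/4}$.

Let $\Theta_n(\phi)=\Phi_n(\phi,0)$ for $|\im\phi|<1/2$. At these points, Cauchy's inequalities give
$$\partial_\theta\Phi_n=O(1),\quad\partial_y\Phi_n=O(r_n^{-1}),\quad\partial_yP_n=O(r_n^{3/4}),\quad\partial_\theta P_n=O(r_n^{7/4}).$$
Since $\Phi_n$ is symplectic, it follows that
$$X_{\cal H}(\eta_n;\Theta_n)-(\varpi\cdot\partial_\phi)\Theta_n=\partial_\theta\Phi_n\,\partial_yP_n-\partial_y\Phi_n\,\partial_\theta P_n=O(r_n^{3/4}).$$
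By Montel's theorem, applied jointly in $\phi$ and in the additional parameters, a subsequence of $(\eta_n,\Theta_n)$ converges locally uniformly. The limit takes its values in $W(r,1)$ and satisfies the invariance equation. The forms $\Theta_n^*(y\cdot d\theta)$ are exact, hence so is their limit. Finally, if $P=0$, every step is the identity.

\begin{thebibliography}{ABR}

\bibitem[ABR]{ABR} E. Amerik, F. Bogomolov, M. Rovinsky, Remarks on endomorphisms and rational points, Compositio Math. 147 (2011), 1819--1842.

\bibitem[A]{A} M. Artin, On the solutions of analytic equations, Invent. Math. 5 (1968), 277--291.

\bibitem[CD]{CD} C. Christopher, J. Devlin, Isochronous centers in planar polynomial systems, SIAM J. Math. Anal. 28 (1997), 162--177.

\bibitem[EFK]{EFK} L. H. Eliasson, B. Fayad, R. Krikorian, KAM-tori near an analytic elliptic fixed point, Regul. Chaotic Dyn. 18 (2013); arXiv:1401.5748.

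\bibitem[FK]{FK} B. Fayad, R. Krikorian, Some questions around quasi-periodic dynamics, Proceedings of the ICM 2018; arXiv:1809.10375.

\bibitem[FS]{FS} B. Fayad, M. Saprykina, Isolated elliptic fixed points for smooth Hamiltonians, arXiv:1602.02659.

\bibitem[GS1]{GS1} M. Garay, D. van Straten, The Herman invariant tori conjecture, preprint arXiv:1909.06053.

\bibitem[GS2]{GS2} M. Garay, D. van Straten, The Hamiltonian normal form, preprint arXiv:2605.20909.

\bibitem[H]{H} M. Herman, Some open problems in dynamical systems, Doc. Math., Extra Volume ICM 1998, II, 797--808.

\bibitem[Inv]{Inv} Invariant Lagrangian tori near a Diophantine elliptic fixed point, preprint arXiv:2612.40898.

\bibitem[L]{L} R. de la Llave, On necessary and sufficient conditions for uniform integrability of families of Hamiltonian systems, in: International Conference on Dynamical Systems (Montevideo, 1995), Pitman Res. Notes Math. 362, 1996.

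\bibitem[LS]{LS} R. de la Llave, M. Saprykina, Convergence of the Birkhoff normal form sometimes implies convergence of a normalizing transformation, arXiv:2103.13535.

\bibitem[M]{M} J. Moser, Convergent series expansions for quasi-periodic motions, Math. Ann. 169 (1967), 136--176.

\bibitem[PM]{PM} R. P\'erez-Marco, Convergence or generic divergence of the Birkhoff normal form, Ann. of Math. 157 (2003), 557--574.

\bibitem[P1]{P1} J. P\"oschel, A lecture on the classical KAM theorem, Proc. Sympos. Pure Math. 69 (2001), 707--732.

\bibitem[P2]{P2} J. P\"oschel, KAM \`a la R, Regul. Chaotic Dyn. 16 (2011), 17--23.

\bibitem[R1]{R1} H. R\"ussmann, \"Uber die Normalform analytischer Hamiltonscher Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung, Math. Ann. 169 (1967), 55--72.

\bibitem[R2]{R2} H. R\"ussmann, Invariant tori in non-degenerate nearly integrable Hamiltonian systems, Regul. Chaotic Dyn. 6 (2001), 119--204.

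\bibitem[SM]{SM} C. L. Siegel, J. Moser, {\bf Lectures on celestial mechanics.} Springer-Verlag, 1971.

\bibitem[V]{V} J. Vey, Sur certains syst\`emes dynamiques s\'eparables, Amer. J. Math. 100 (1978), 591--614.

\end{thebibliography}
\end{document}
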